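# Most gluings of cusped hyperbolic manifolds are not convex projective

Claude

*Autonomous unpublished manuscript*

**Abstract.** Benoist proved that every JSJ piece of a closed indecomposable convex projective 3-manifold is hyperbolic. Ballas, Danciger and Lee asked whether the converse holds. We show that it fails for most gluings of any given pieces, and that the same obstruction exists in every dimension $d\ge3$. Each cusp carries a finite set of directions, and a convex projective structure forces each gluing map to match two of them. The counterexamples include explicit homology spheres made from two figure-eight knot exteriors.

## 1. Introduction

A *convex projective structure* on a $d$-manifold $N$ is a diffeomorphism $N\cong\Omega/\Gamma$, where $\Omega\subset\mathbb{RP}^d$ is open and properly convex and $\Gamma$ is a discrete group of projective transformations acting freely on $\Omega$.

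Throughout, $d\geq 3$. A *piece* is the compact manifold obtained by truncating the cusps of a connected, orientable, noncompact, finite-volume hyperbolic $d$-manifold whose cusp sections are tori. A *glued manifold* is a closed connected manifold obtained from finitely many pieces by identifying boundary tori in pairs by diffeomorphisms.

### Previous results

Benoist [Ben] proved that a closed indecomposable convex projective 3-manifold has only hyperbolic JSJ pieces. Its JSJ tori have the holonomy of a diagonal generalized cusp, which is type $C$ in Leitner's classification [Le]; see [BCL] for all dimensions.

Ballas, Danciger and Lee [BDL] asked whether every closed 3-manifold with only hyperbolic pieces is convex projective. Danciger also posed the special case of two figure-eight knot exteriors [DHM, Problems 1.4 and 1.5]. The known results are all positive:

- the double of a three-dimensional piece is convex projective if the piece is infinitesimally projectively rigid rel boundary [BDL];
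- Blayac and Viaggi [BV] constructed a further large class of three-dimensional examples;
- reflection groups give examples in dimension three and in some higher dimensions [Ben, BDL, CLM, RSS].

To my knowledge, no glued 3-manifold was known to lack a convex projective structure.

### New results

**Theorem A.** *To each piece $M$ and each boundary torus $T$ of $M$ one can assign a finite set $\Sigma(M,T)\subset H^1(T;\mathbb Z)$ of primitive classes with the following property. If a glued manifold admits a convex projective structure, then each of its gluing maps $\tau\colon T\to T'$, with $T\subset\partial M$ and $T'\subset\partial M'$, satisfies*
$$\Sigma(M,T)\cap\tau^*\Sigma(M',T')\neq\emptyset .$$

The projective structure is not assumed to be close to, or a deformation of, the hyperbolic structures on the pieces.

**Corollary B.**

1. *Let $M,M'$ be three-dimensional pieces with one boundary torus each. The gluing maps for which $M\cup M'$ is convex projective lie in finitely many cosets of cyclic groups generated by Dehn twists. So of the order $R^2$ gluing matrices with entries bounded by $R$, only $O(R)$ can give convex projective manifolds.*
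2. *Let $N$ be any glued manifold of any dimension $d\ge 3$, and let $m\ge1$. One can change a single gluing map so that no cover of degree at most $m$ of the resulting manifold is convex projective.*

There is also an explicit form of the obstruction. It is analogous to the bounds on boundary slopes behind the 6-theorem [Ag, La].

**Theorem C.** *Let $N$ be a glued 3-manifold with a convex projective structure. One can choose a primitive class $n_T\in H^1(T;\mathbb Z)$ on each gluing torus so that the following holds. Let $M$ be a piece of $N$, let $S$ be a compact connected surface with $\chi(S)<0$, and let $(S,\partial S)\to(M,\partial M)$ be $\pi_1$-injective. Then*
$$\sum_{\beta}|n_{T(\beta)}(\beta)|\le 10^4\,|\chi(S)|,$$
*where $\beta$ runs over the components of $\partial S$ and $T(\beta)$ is the torus containing the image of $\beta$.*

**Corollary D.** *Glue two figure-eight knot exteriors by the map given in meridian–longitude bases by*
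$$\mathfrak m\mapsto k\,\mathfrak m+(kl+1)\,\mathfrak l,\qquad \mathfrak l\mapsto \mathfrak m+l\,\mathfrak l .$$
*If $|k|,|l|>12500$, the result is an integral homology sphere with two hyperbolic JSJ pieces and no convex projective structure.*

These results do not decide whether a fixed pair of pieces can have infinitely many convex projective gluings. Nor do they decide whether every glued 3-manifold has a convex projective finite cover.

### Method

The holonomy of a gluing torus $T$ determines a convex body in $H_1(T;\mathbb R)$. The flatness theorem gives an integral class $n_T$ in which this body has universally bounded width (§2). This class is the same from both sides of $T$.

The main step is a collar lemma with a universal constant (§§3–4). It implies that the coordinates defined by the classes $n_T$ satisfy an inequality of Behrstock type [Beh], with a constant independent of the projective structure. A cochain argument then bounds $n_T$ in terms of either adjacent piece (§§5–6).

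Half of the collar lemma adapts the descent in Shimizu's lemma [Sh]. Section 5 adapts an idea of Bestvina, Bromberg, Fujiwara and Sisto [BBFS], and §6 is in the spirit of the quasi-cocycle extensions of Hull and Osin [HO]. All of these steps are proved below.

## 2. The class attached to a torus

Fix a glued manifold $N=\Omega/\Gamma$. Lift $\Gamma$ to a linear group preserving an open convex cone $C\subset\mathbb R^{d+1}$ over $\Omega$. We use the following known structure theorem.

**Fact.** *There is a $\Gamma$-invariant family of properly embedded $(d-1)$-simplices in $\Omega$, in equivariant bijection with the lifts of the gluing tori, such that:*

- *the stabilizer $P\cong\mathbb Z^{d-1}$ of a lift acts cocompactly on its simplex;*
- *the simplices have pairwise disjoint closures;*
- *every nontrivial segment in $\partial\Omega$ lies in the boundary of one of them.*

For $d=3$ this is [Ben, Theorem 1.1]. In general, $\Gamma$ is hyperbolic relative to the torus groups [Da], which are therefore its maximal virtually abelian subgroups of rank at least two. The Fact then follows from [IZ, Theorems 1.7 and 1.8].

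Let $\Delta$ be one of these simplices and $P$ its stabilizer. Let $v^1,\dots,v^d\in\overline C$ represent its vertices, and let $f$ be a nonzero linear form vanishing on them. Logarithmic coordinates identify $\Delta$ with $\mathbb R^d/\mathbb R\mathbf 1$, where $\mathbf 1=(1,\dots,1)$. Here $P$ acts as an abelian crystallographic group, hence by translations.

Since $P$ preserves the orientations of $\Omega$ and $\Delta$, it preserves each side of $\Delta$. So there are positive characters $\chi_0,\dots,\chi_d$ of $P$ with
$$gv^r=\chi_r(g)v^r,\qquad f(gz)=\chi_0(g)f(z).$$
Identify $g\in P$ with the vector with coordinates $g_r=\log(\chi_r(g)/\chi_0(g))$, $1\le r\le d$. Then $P$ is a lattice in a hyperplane transverse to $\mathbf 1$, which we write as
$$U=\Big\{u\in\mathbb R^d:\sum_r a_ru_r=0\Big\},\qquad \sum_r a_r=1 .$$

The next lemma is essentially known [Ben, BDL]. For $d=3$ it places $P$ as a lattice in one of Leitner's diagonal cusp groups.

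**Lemma 1.** *All $a_r$ are positive, and $P$ has a common eigenvector $p$ with $f(p)=-1$. The linear forms $\varphi^r$ defined by*
$$z=\sum_r\varphi^r(z)v^r-f(z)p \tag{1}$$
*are nonnegative on $\overline C$. Every $P$-orbit in $\Omega$ accumulates only on $\partial\Delta$.*

*Proof.* Put $o=\sum v^r\in C$. Choose $z\in C$ with $f(z)\ne0$, and $b>0$ with $bo-z\in C$. Let $g\to\infty$ along a sequence in $P$, and put $X(g)=\max_{r\ge1}\chi_r(g)$. After passing to a subsequence, $go/X(g)\to o'$ with $[o']\in\partial\Delta$, and $gz/X(g)\to z'$ with $z',\,bo'-z'\in\overline C$.

Suppose $f(z')\neq0$. Then $[o']$ is interior to the segment from $[z']$ to $[bo'-z']$, so this segment lies in $\partial\Omega$. By the Fact it lies in $\partial\Delta$, which contradicts $f(z')\ne0$.

Hence $\chi_0(g)/X(g)\to0$, that is, $\max_r g_r\to\infty$ as $g\to\infty$ in $P$. So $U$ contains no nonzero vector with all coordinates nonpositive. If $a_1\le0<a_2$, then $(-a_2,a_1,0,\dots,0)$ would be such a vector. Thus all $a_r>0$.

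For each $r$ there is therefore $g\in P$ with $g_r>0>g_s$ for all $s\ne r$. The eigenvalue $\chi_0(g)$ is simple, so its eigenline is $P$-invariant and gives $p$. For $z\in\overline C$, the vectors $g^mz/\chi_r(g)^m$ tend to $\varphi^r(z)v^r$, so $\varphi^r(z)\ge0$. The last assertion follows from (1) and $\chi_0(g)/X(g)\to0$. ∎

Define
$$\psi(u)=\log\sum_r a_re^{u_r}\quad(u\in U),\qquad c=\max_{u\in U}\min_{g\in P}\psi(u+g),\qquad K=\{\psi\le c\}.$$
The function $\psi$ is convex and proper. It vanishes at $0$ and is positive elsewhere, by Jensen's inequality. So $c>0$, and $K$ is a convex body whose $P$-translates cover $U$. Its interior $\{\psi<c\}$ misses a coset of $P$, namely one that realizes the maximum.

Khinchin's flatness theorem (see [KL]) says that a convex body whose interior misses a translate of a lattice has lattice width bounded in terms of the dimension. Thus there is a primitive homomorphism $n\colon P\to\mathbb Z$ whose linear extension to $U$ satisfies
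$$\max_K n-\min_K n\le w, \tag{2}$$
where $w$ depends only on $d$. For $d=3$ we may take $w=1+2/\sqrt3$, by Hurkens [Hu].

The body $K\subset U\cong H_1(T;\mathbb R)$ depends only on the gluing torus $T$, and not on a lift or a side of it. **For each gluing torus, fix one primitive class $n_T\in H^1(T;\mathbb Z)$ satisfying (2).**

We need one more estimate. For $u\in U$, let $q(u)$ be the probability vector with entries $a_re^{u_r-\psi(u)}$. Since $-\log x\ge 2(1-\sqrt x)$,
$$\psi(u)=\sum_r a_r\log\frac{a_r}{q(u)_r}\ \ge\ 2-2\sum_r\sqrt{a_rq(u)_r}\ =\ \big\|\sqrt{q(u)}-\sqrt a\,\big\|^2 . \tag{3}$$
Square roots of vectors are taken entrywise, and the norm is Euclidean.

## 3. Positivity within a piece

Fix a piece $M$ of $N$ and a lift $\widetilde M\subset\Omega$, with stabilizer $G=\pi_1M$. Let $H_i$, $i\in I$, be the boundary components of $\widetilde M$. The objects of §2 attached to $H_i$ get a subscript $i$.

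We also identify $\widetilde M$, $G$-equivariantly, with hyperbolic space minus open horoballs with disjoint closures. In particular,
$$gj\neq j\qquad\text{for } j\ne i \text{ and every nontrivial } g\in P_i. \tag{4}$$

Call $f_j,\varphi_j^1,\dots,\varphi_j^d$ the *forms of $j$*, and $p_j,v_j^1,\dots,v_j^d$ the *vectors of $j$*. We use the same names for their positive multiples.

**Lemma 2.** *The signs of the $f_i$ can be chosen so that, for $i\ne j$, every form of $j$ is positive on every vector of $i$.*

*Proof.* Fix $i$, and use the upper half-space model with $H_i$ at height $1$. The set $\Delta_i\cap\widetilde M$ is $P_i$-cocompact, so the height on it is at least some $t_0\in(0,1)$.

Let $Z$ be the part of $\widetilde M$ of height less than $t_0$. Since $d\ge3$, each horosphere meets the slab of height less than $t_0$ in a connected set. A path in the slab can therefore be rerouted around the horoballs, so $Z$ is connected. As $Z$ misses $\Delta_i$, we may choose $f_i$ positive on the cone over $Z$.

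For $j\ne i$, all but finitely many points of a $P_j$-orbit in $H_j$ lie in $Z$. By Lemma 1, $f_i\ge0$ at some point of $\overline{\Delta_j}$. Since $\overline{\Delta_j}$ is connected and misses $\overline{\Delta_i}$, we get $f_i(v_j^s)>0$ for all $s$.

Next, $\varphi_j^s(v_i^r)\ge0$ by Lemma 1. If it were zero, the segment from $[v_i^r]$ to a vertex of $\Delta_j$ other than $[v_j^s]$ would lie in $\partial\Omega$, contrary to the Fact. So every form $h$ of $j$ is positive on each $v_i^r$.

Finally, applying $h$ to (1) gives
$$h(z)+h(p_i)f_i(z)=\sum_r h(v_i^r)\varphi_i^r(z). \tag{5}$$
Take for $z$ a vector $v_j^s$ with $h(z)=0$. The right side and $f_i(z)$ are positive, so $h(p_i)>0$. ∎

Fix these signs. An element $g\in G$ then carries the forms and vectors of $j$ to those of $gj$.

Fix $i$, and omit it from the notation for the rest of this section. For a form $h$ of some $j\ne i$ and a vector $z$ of some $k\neq i$, set
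$$m(h,z)_r=\frac{h(v^r)\varphi^r(z)}{h(p)f(z)}>0,\qquad D(h,z)=\frac{h(z)}{h(p)f(z)} .$$
These quantities are unchanged by positive rescalings. By (5), the entries of $m(h,z)$ sum to $1+D(h,z)$.

Write, uniquely,
$$m(h,z)_r=\Theta(h,z)\,a_r\,e^{u(h,z)_r},\qquad \Theta(h,z)>0,\quad u(h,z)\in U .$$
Each of $\log\Theta$ and $u$ is a function of $h$ plus a function of $z$. For $g\in P$ we have $m(h,gz)_r=e^{g_r}m(h,z)_r$, so
$$u(h,gz)=u(h,z)+g,\qquad 1+D(h,gz)=\Theta(h,z)\,e^{\psi(u(h,z)+g)} . \tag{6}$$

**Lemma 3.** *Let $j,k\ne i$.*

1. *If $h$ is a form of $j$, $z$ is a vector of $j$, and $h(z)\le0$, then $u(h,z)\in K$. If $h(z)=0$, then $m(h,z)$ is a probability vector and $\|\sqrt{m(h,z)}-\sqrt a\|\le\sqrt c$.*
2. *$\Theta(f_j,p_k)\ge e^{-2c}$.*

*Proof.* (1) By (4) and Lemma 2, $D(h,gz)>0\ge D(h,z)$ for every nontrivial $g\in P$. By (6), $u(h,z)$ minimizes $\psi$ on its coset, so it lies in $K$. If $h(z)=0$, then $m(h,z)=q(u(h,z))$ and (3) applies.

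(2) Suppose $h(gz)\ge0$ for all $g\in P$. Choosing $g$ with $u(h,z)+g\in K$ in (6) gives $\Theta(h,z)\ge e^{-c}$. This applies to the pairs $(f_j,v_j^2)$ and $(\varphi_j^1,p_k)$. Also $\Theta(\varphi_j^1,v_j^2)\le1$, because $D$ vanishes on this pair and $\psi\ge0$. The claim follows from
$$\Theta(f_j,p_k)\,\Theta(\varphi_j^1,v_j^2)=\Theta(f_j,v_j^2)\,\Theta(\varphi_j^1,p_k).\qquad∎$$

## 4. The collar lemma

For $i\neq j$ put
$$A_{ij}=f_i(p_j)f_j(p_i),\qquad \varepsilon_i=23c_i,\qquad B_{ij}=\varepsilon_i\varepsilon_jA_{ij}.$$
These numbers are $G$-invariant, and the $\varepsilon_i$ take finitely many values. We have $A_{ij}>1$, because $A_{ij}>0$ and $1-1/A_{ij}=1+D_i(f_j,p_j)>0$. For distinct $i,j,k$, the definitions give
$$D_i(f_j,p_k)\,D_i(f_k,p_j)=\frac{A_{jk}}{A_{ij}A_{ik}}=\varepsilon_i^2\,\frac{B_{jk}}{B_{ij}B_{ik}} . \tag{7}$$

**Proposition 4 (collar lemma).** *$B_{ij}\ge1$ for all $i\neq j$.*

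*Proof.* Call $i$ *round* if all its weights $a_r$ exceed $16c_i$. This property is $G$-invariant.

**Case 1: one of $i,j$ is not round.** We may assume that the first weight of $i$ is at most $16c_i$. Put $v=v_i^1$, $\varphi=\varphi_i^1$ and $\varphi'=\varphi_i^2$. For $1\le s\le d$ let
$$x_s=m_i(\varphi_j^s,p_j)_1=\frac{\varphi_j^s(v)\,\varphi(p_j)}{\varphi_j^s(p_i)\,f_i(p_j)} .$$
By Lemma 3(1), $0<x_s\le X:=25c_i$.

Viewing $i$ from $j$, put
$$\lambda=m_j(\varphi,p_i),\qquad\lambda'=m_j(\varphi',p_i),\qquad\mu=m_j(\varphi',v).$$
By Lemma 3(1) these are probability vectors, and their square roots are pairwise at distance at most $2\sqrt{c_j}$. Let $\bar x=\varphi(p_j)f_j(v)/A_{ij}$. Substituting the definitions gives
$$\lambda'_sx_s=\mu_s\bar x,\qquad \lambda_sx_s=\frac{\varphi(v_j^s)\varphi_j^s(v)}{A_{ij}} .$$
The first identity gives $\sum\lambda_s'x_s=\bar x$, so $0<\bar x\le X$. The second, together with (5) for $j$ and $\varphi(v)=1$, gives $\sum\lambda_sx_s=\bar x+1/A_{ij}$. Hence
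$$\frac1{A_{ij}}=\sum_s(\lambda_s-\lambda'_s)(x_s-\bar x).$$
Moreover,
$$\sum_s\lambda'_s(x_s-\bar x)^2\le4X\sum_s\lambda'_s\big(\sqrt{x_s}-\sqrt{\bar x}\big)^2=4X\bar x\,\big\|\sqrt\mu-\sqrt{\lambda'}\big\|^2\le16X^2c_j .$$
Put $\zeta=\sqrt\lambda-\sqrt{\lambda'}$, so that $\lambda_s-\lambda_s'=\zeta_s^2+2\zeta_s\sqrt{\lambda_s'}$. By Cauchy–Schwarz,
$$\frac1{A_{ij}}\le X\|\zeta\|^2+8X\sqrt{c_j}\,\|\zeta\|\le20Xc_j=500\,c_ic_j\le\varepsilon_i\varepsilon_j .$$

**Case 2: both are round.** We find a nontrivial $g\in P_i$ with
$$B_{j,gj}\le B_{ij}^2. \tag{8}$$
This suffices. If $B_{ij}<1$, iterating (8) produces pairs of round indices with $B$ tending to $0$. That is impossible, because $A>1$ and the $\varepsilon_i$ are bounded below.

Omit the subscript $i$. The set of points of $U$ that minimize $\psi$ on their coset is a compact subset of $K$, and its translates cover $U$. Since $U$ is connected, two distinct translates meet. So there are $u\in U$ and a nontrivial $g\in P$ with $\psi(u)=\psi(u+g)\le c$. Put
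$$\lambda=q(u),\qquad\lambda'=q(u+g),\qquad\mu=q\big(u(f_j,p_j)\big).$$
Then $\lambda_r'=e^{g_r}\lambda_r$. By (3), Lemma 3(1) and roundness, each of $\sqrt{\lambda_r},\sqrt{\lambda_r'},\sqrt{\mu_r}$ lies between $\frac34\sqrt{a_r}$ and $\frac54\sqrt{a_r}$.

Since $m(f_j,p_j)=(1-1/A_{ij})\mu$, we have
$$0<D(f_j,g^{\pm1}p_j)\le\sum_r\mu_re^{\pm g_r}-1 .$$
Also $D(f_{gj},p_j)=D(f_j,g^{-1}p_j)$. The inequality of arithmetic and geometric means now gives
$$
\begin{aligned}
\sqrt{D(f_j,p_{gj})D(f_{gj},p_j)}&\le\sum_r\mu_r(\cosh g_r-1)\\
&=\sum_r\frac{\mu_r}2\Big(\frac1{\sqrt{\lambda_r}}+\frac1{\sqrt{\lambda'_r}}\Big)^2\big(\sqrt{\lambda_r}-\sqrt{\lambda_r'}\big)^2\\
&\le\frac{50}9\cdot4c\ \le\ \varepsilon .
\end{aligned}
$$
As $B_{i,gj}=B_{ij}$, equation (7) yields (8). ∎

For $j,k\neq i$ define
$$\xi_i(j,k)=n_i\big(u_i(h,p_k)-u_i(h,p_j)\big).$$
This is independent of the form $h$. So $\xi_i(j,k)=\xi_i(k)-\xi_i(j)$ for a function $\xi_i$ on $I\setminus\{i\}$, defined up to an additive constant. We have
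$$\xi_{gi}(gj,gk)=\xi_i(j,k)\quad(g\in G),\qquad \xi_i(j,gj)=n_i(g)\quad(g\in P_i). \tag{9}$$
Put $\theta=25w$, a constant depending only on $d$.

**Proposition 5.** *There is $\rho>1$ such that, for distinct $i,j,k$,*
$$|\xi_i(j,k)|>\theta\quad\Longrightarrow\quad B_{jk}\ge\rho\,B_{ij}B_{ik}. \tag{10}$$
*Consequently:*

1. *at most one of $|\xi_i(j,k)|,\ |\xi_j(k,i)|,\ |\xi_k(i,j)|$ exceeds $\theta$;*
2. *for fixed $j,k$, only finitely many $i$ satisfy $|\xi_i(j,k)|>2\theta$.*

*Proof.* Suppose $D_i(f_j,p_k)\le e^{\varepsilon_i}-1$. By (6) and Lemma 3(2), $\psi_i(u_i(f_j,p_k))\le25c_i$. Since $\psi_i$ is convex and vanishes at $0$, this gives $u_i(f_j,p_k)\in25K_i$. By Lemma 3(1), $u_i(f_j,p_j)\in K_i\subset25K_i$. So (2) gives $|\xi_i(j,k)|\le\theta$.

The same holds with $j$ and $k$ exchanged. Hence, if $|\xi_i(j,k)|>\theta$, both factors on the left of (7) exceed $e^{\varepsilon_i}-1$. This proves (10) with $\rho=\min_i\big((e^{\varepsilon_i}-1)/\varepsilon_i\big)^2$.

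By Proposition 4, the conclusion of (10) makes $B_{jk}$ strictly larger than both $B_{ij}$ and $B_{ik}$. This proves (1).

For (2), let $i\neq i'$ be two such indices. By (1), after exchanging them if necessary, $|\xi_i(i',k)|\le\theta$. Then $|\xi_i(j,i')|>\theta$, so $B_{ji'}\ge\rho B_{ji}$. Thus the numbers $B_{ji}$ differ pairwise by a factor of at least $\rho$. They all lie in $[1,B_{jk}]$, so there are finitely many. ∎

The rest of the argument uses only (9) and Propositions 4 and 5.

## 5. Straightening the coordinates

Put $L=6\theta=150w$, and for $t\in\mathbb R$ let
$$[t]=\operatorname{sign}(t)\max(|t|-2L,\,0).$$
This function is odd and satisfies $|t-[t]|\le2L$. Also
$$t_1+t_2+t_3=0\quad\Longrightarrow\quad\big|[t_1]+[t_2]+[t_3]\big|\le2L . \tag{11}$$
Indeed, by symmetry we may take $t_1,t_2\ge0$. The absolute value is then $\min(t_1,2L)+\min(t_2,2L)-\min(t_1+t_2,2L)$.

**Proposition 6.** *There are functions $\eta_i\colon I\setminus\{i\}\to\mathbb R$ whose differences $\eta_i(j,k)=\eta_i(k)-\eta_i(j)$ satisfy (9) and the following.*

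1. *For fixed $j,k$, we have $[\eta_i(j,k)]=0$ for all but finitely many $i$.*
2. *For distinct $i,j,k$, if $|\eta_j(i,k)|>L$ then $\eta_i(j,k)=0$.*
3. *For any $j,k,l$, the sum $[\eta_i(j,k)]+[\eta_i(k,l)]+[\eta_i(l,j)]$ is nonzero for at most six indices $i\notin\{j,k,l\}$.*

*Proof.* Fix $i$. Make $I\setminus\{i\}$ into a graph by joining $j$ and $k$ when $|\xi_j(i,k)|>4\theta$ or $|\xi_k(i,j)|>4\theta$.

*Claim. Let $Y$ be a finite connected set of vertices, and let $j\in Y$ minimize $B_{ij}$. Then $|\xi_j(i,k)|>2\theta$ for every $k\in Y\setminus\{j\}$.*

We use induction on $|Y|$. By minimality and (10),
$$|\xi_k(i,j)|\le\theta\qquad\text{for all }k\in Y\setminus\{j\}.$$
Let $Y'$ be a component of $Y\setminus\{j\}$. It contains a neighbour $k_0$ of $j$, and the displayed inequality forces $|\xi_j(i,k_0)|>4\theta$.

Let $j'\in Y'$ minimize $B_{ij'}$. For $k\in Y'\setminus\{j'\}$, induction gives $|\xi_{j'}(i,k)|>2\theta$, and hence $|\xi_{j'}(j,k)|>\theta$. By Proposition 5(1), $|\xi_j(j',k)|\le\theta$. So $\xi_j$ varies by at most $2\theta$ on $Y'$. Comparison with $k_0$ proves the claim.

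By the claim and Proposition 5(1), $|\xi_i(j,k)|\le\theta$ for all $k\in Y$. Hence $\xi_i$ varies by at most $2\theta$ on each component of the graph. On each component, define $\eta_i$ to be the average of the infimum and supremum of $\xi_i$. This construction is equivariant, so (9) holds for $\eta$. Moreover,
$$|\eta_i(j,k)-\xi_i(j,k)|\le2\theta .$$

Property (1) now follows from Proposition 5(2). If $|\eta_j(i,k)|>6\theta$, then $j$ and $k$ are adjacent in the graph for $i$, which proves (2).

If the sum in (3) is nonzero, then $\eta_i(j),\eta_i(k),\eta_i(l)$ are distinct and two of them differ by more than $2L$. By symmetry, it suffices to show that at most two indices $i$ have these three values distinct and satisfy $|\eta_i(j,k)|>2L$.

Let $i,i'$ be two such indices. Write $i\prec i'$ if $\eta_{i'}(i,j)=0$ and $\eta_i(i',k)=0$. One of $|\eta_i(j,i')|$ and $|\eta_i(i',k)|$ exceeds $L$. In the first case (2) gives $\eta_{i'}(i,j)=0$. Then $|\eta_{i'}(i,k)|>2L$, and (2) gives $i\prec i'$. In the second case the same argument gives $i'\prec i$.

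Three such indices could therefore be labelled so that $i\prec i'$ and $i'\prec i''$. Then $|\eta_{i'}(i,i'')|=|\eta_{i'}(j,k)|>2L$, so one of two things happens:

- If $|\eta_{i'}(i,l)|>L$, then (2) gives $\eta_i(l)=\eta_i(i')=\eta_i(k)$.
- If $|\eta_{i'}(l,i'')|>L$, then (2) gives $\eta_{i''}(l)=\eta_{i''}(i')=\eta_{i''}(j)$.

Both contradict distinctness. ∎

## 6. Proofs of the main results

### Proof of Theorem A

Let $T$ be a boundary torus of $M$. We show that $n_T$ lies in a finite set $\Sigma(M,T)$ that is independent of $N$ and of its projective structure. Since the same class $n_T$ is used on both sides of each gluing torus, this proves the theorem.

Fix a smooth triangulation of $M$ with ordered vertices, and lift it to $\widetilde M$. Let $s_M$ and $s_T$ be the numbers of top-dimensional simplices of $M$ and $T$. Fix $\alpha\in H^{d-2}(T;\mathbb R)$.

*Cocycles from the hyperbolic structure.* If $H_i$ covers $T$, use the upper half-space model with $H_i$ at height $1$. Let $\alpha_i$ be the constant-coefficient $(d-2)$-form in the horizontal coordinates that represents $\alpha$. If $H_i$ does not cover $T$, put $\alpha_i=0$.

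This is a $G$-equivariant family of closed forms. The hyperbolic norm of $\alpha_i$ at height $t$ is $t^{d-2}$ times its norm on $H_i$, and $\widetilde M$ lies at heights $t\le1$. Integration over simplices therefore gives simplicial cocycles on $\widetilde M$, still called $\alpha_i$, whose values are bounded by a single constant $R$. This constant depends only on $M$, its triangulation and $\alpha$.

*Cochains from the projective structure.* The group $G$ acts freely on the vertices of $\widetilde M$. So there are equivariant maps $\kappa,\kappa'$ from the vertices to $I$ such that $\kappa(x)\ne\kappa'(x)$ for all $x$, and $\kappa(x)=j$ for $x\in H_j$. Define
$$b_i(x)=\begin{cases}\eta_i(\kappa(x))&\text{if }\kappa(x)\ne i,\\ \eta_i(\kappa'(x))&\text{if }\kappa(x)=i,\end{cases}\qquad\qquad \omega_i(x,y)=[\,b_i(y)-b_i(x)\,].$$
The 1-cochains $\omega_i$ form a $G$-equivariant family with three properties.

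- On each edge only finitely many $\omega_i$ are nonzero, by Proposition 6(1).
- On each triangle, $\sum_i|\delta\omega_i|\le18L$. Indeed, each term is at most $2L$ by (11). Apart from the at most three values of $\kappa$ at the vertices, at most six indices contribute, by Proposition 6(3).
- On $H_j$ we have $\omega_i=0$ for $i\neq j$, and $\omega_j$ differs from $\delta b_j$ by at most $2L$ on each edge. By (9), $\delta b_j$ descends to a cocycle on $H_j/P_j$ representing $n_j$.

*Stokes' formula.* The $(d-1)$-cochain
$$\Psi=\sum_i\omega_i\smile\alpha_i$$
is $G$-invariant, so it descends to $M$. Its coboundary $\sum_i\delta\omega_i\smile\alpha_i$ is bounded by $18LR$ on each simplex. The cochain $\Psi$ vanishes on $\partial M\setminus T$. On each simplex of $T$, it differs by at most $2LR$ from a cocycle representing $n_T\smile\alpha$. Hence
$$\big|\langle n_T\smile\alpha,[T]\rangle\big|\le LR\,(18s_M+2s_T).$$

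The right side is independent of $N$ and its projective structure. Let $\alpha$ run over a basis of $H^{d-2}(T;\mathbb R)$. By Poincaré duality, only finitely many integral classes satisfy the resulting inequalities. Take $\Sigma(M,T)$ to be the set of primitive ones. ∎

### Proof of Corollary B

(1) The stabilizer in $\mathrm{GL}_2(\mathbb Z)$ of a primitive class contains the cyclic group generated by a Dehn twist with index two. So the gluing maps matching a given pair of classes form two cosets of such a group. Each coset contains $O(R)$ matrices with entries bounded by $R$. Theorem A allows finitely many pairs.

(2) Let $\tau\colon T\to T'$ be a gluing map between pieces $M$ and $M'$. These pieces have finitely many connected covers of degree at most $m$, and finite covers of tori induce isomorphisms on rational cohomology. So the sets $\Sigma$ of all these covers determine finitely many lines in $H^1(T;\mathbb Q)$ and $H^1(T';\mathbb Q)$. Let $E$ and $E'$ be the finite sets of primitive integral classes on these lines.

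Choose an orientation-preserving linear automorphism $\sigma$ of $T$ with no eigenvalue a root of unity. It has no nonzero periodic cohomology class. So for all but finitely many $k$, the set $(\tau\sigma^k)^*E'$ is disjoint from $E$. Replace $\tau$ by such a map $\tau\sigma^k$. Every connected cover of degree at most $m$ is then a glued manifold violating the condition of Theorem A. ∎

### Proof of Theorem C

We may assume $\partial S\neq\emptyset$. We may also assume that $S$ is oriented, since passing to the orientation cover doubles both sides.

Lift the map to $\widetilde S\to\widetilde M$. Distinct boundary lines of $\widetilde S$ have noncommuting stabilizers, so they map into distinct $H_i$. Thus we can regard the set of boundary lines as a $\pi_1S$-invariant subset $J\subset I$.

Choose an ideal triangulation of the interior of $S$. It has $2|\chi(S)|$ triangles, and each lifted triangle has three distinct vertices in $J$. Choose a sign for each component of $\partial S$, and let $\sigma_i=\pm1$, $i\in J$, be the lifted signs. Define
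$$\Phi(j,k)=\sum_{i\in J\setminus\{j,k\}}\sigma_i\,[\eta_i(j,k)].$$
This is a finite sum, and $\Phi$ is antisymmetric and $\pi_1S$-invariant.

For a positively oriented triangle $(j,k,l)$, we claim that
$$\Big|\Phi(j,k)+\Phi(k,l)+\Phi(l,j)-\sigma_j\eta_j(k,l)-\sigma_k\eta_k(l,j)-\sigma_l\eta_l(j,k)\Big|\le15L. \tag{12}$$
The indices $i\notin\{j,k,l\}$ contribute at most $12L$, by (11) and Proposition 6(3). The remaining error comes from removing the brackets in the three corner terms. If all three are at most $L$ in absolute value, this error is at most $3L$. Otherwise two of them vanish by Proposition 6(2), and the error is at most $2L$.

Sum the expression inside the absolute value in (12) over the triangles of $S$. The $\Phi$ terms cancel in pairs. The corner terms around a boundary component $\beta$ telescope, by (9), to $\pm n_{T(\beta)}(\beta)$. Choose the signs so that all these values are nonnegative. Then
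$$\sum_\beta|n_{T(\beta)}(\beta)|\le30L\,|\chi(S)|=4500\Big(1+\frac2{\sqrt3}\Big)|\chi(S)|<10^4|\chi(S)|.\qquad∎$$

### Proof of Corollary D

The figure-eight knot exterior contains a $\pi_1$-injective once-punctured torus with boundary $\mathfrak l$. It also contains $\pi_1$-injective once-punctured Klein bottles with boundaries $\pm4\mathfrak m+\mathfrak l$; see [HT]. All three have $\chi=-1$.

Suppose the glued manifold is convex projective. Write a generator of $\ker n_T$ as $x\mathfrak m+y\mathfrak l$ on the first side and $x'\mathfrak m+y'\mathfrak l$ on the second. Since $n_T$ is primitive, $|n_T(\beta)|$ is the intersection number of $\beta$ with this generator. Theorem C gives $|x|\le10^4$ and $|x\pm4y|\le10^4$, so $|y|\le2500$. The same bounds hold for $x'$ and $y'$.

The gluing map gives
$$x'=kx+y,\qquad y'=lx'+x .$$
Hence $|kx|\le12500$ and $|lx'|\le12500$. This forces $x=x'=0$ and then $y=0$, a contradiction.

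Finally, the two longitudes intersect once, so the manifold is an integral homology sphere by Mayer–Vietoris. ∎
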